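\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{Generic Arnold diffusion on sets of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider smooth time-periodic perturbations of a convex integrable Hamiltonian with two degrees of freedom. We prove that a cusp-generic perturbation has a totally elliptic periodic orbit, surrounded by a positive measure set of KAM tori, whose actions visit any prescribed open sets. For a cusp-generic nearly integrable symplectic map of the four-torus it follows that the actions grow linearly in time on a set of positive Lebesgue measure. Their mean square therefore grows quadratically, and the diffusion coefficient is infinite.
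\end{abstract}

\section{Introduction}

In an integrable Hamiltonian system the action variables $p$ are constant. When a small perturbation is added,
\begin{equation}\label{H}
H=H_0(p)+\eps P(\theta,p,t),
\end{equation}
the Kolmogorov--Arnold--Moser (KAM) theory shows that most initial conditions lie on invariant tori, where the actions stay close to their initial values forever. With two and a half or more degrees of freedom these tori do not divide the phase space. Arnold \cite{A} constructed an example in which the actions change by an amount independent of $\eps$, and conjectured that this is typical.

For convex $H_0$ and smooth perturbations the conjecture is now a theorem, with genericity understood in the ``cusp'' sense of Mather \cite{M04}. We refer to Kaloshin and Zhang \cite{KZ} and Cheng \cite{C}, and to \cite{BKZ,CX} for higher dimensions. In the analytic category, generic drift was established by Gelfreich and Turaev \cite{GT} for a priori chaotic maps and by Chen and de la Llave \cite{CL} for a priori unstable systems. The recent preprint \cite{An} addresses the a priori stable case.

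These results assert that drifting orbits exist. It is natural to ask whether Lebesgue measure sees them. For a drift over a finite distance the answer is trivially positive, since a finite piece of orbit is followed by all nearby orbits. For a drift which never stops the question is quite different. The known constructions produce orbits that follow hyperbolic objects, and they say nothing about the measure of the set of unbounded orbits. Marco and Sauzin \cite{MS} found Gevrey near-integrable maps in which a whole open set drifts to infinity, see also \cite{LMS}, but these maps are very special. Du \cite{Du} obtained orbits with linear drift for generic twist maps of low regularity. We do not know of an earlier result that gives unbounded drift with positive measure for generic nearly integrable systems.

The question also matters for the statistical description of the phenomenon. Following Chirikov \cite{Ch}, one often studies maps which are periodic in the actions, such as
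\begin{equation}\label{Fr}
\bar p=p-\eps\nabla V(\theta),\qquad \bar\theta=\theta+\bar p,\qquad \theta\in\T^2,
\end{equation}
and measures the instability by the diffusion coefficient $\lim t^{-1}\langle|p(t)-p(0)|^2\rangle$, where the average is taken over the torus $\T^4$. Far from integrability this limit can be infinite because of {\em accelerator modes}: elliptic periodic orbits on the torus along which $p$ gains an integer vector in each period \cite{Ch,KM}. Close to integrability an accelerator mode would have to perform Arnold diffusion around the whole torus of actions and still be linearly stable.

We prove that such orbits do exist, and that their existence is generic. In informal terms the result is the following.

\smallskip\noindent
{\em For a generic small perturbation of a convex integrable system with two and a half degrees of freedom, Arnold diffusion along a prescribed route is performed by a totally elliptic periodic orbit and by a positive measure set of KAM tori around it. If the system is periodic in the actions, the actions grow linearly on a set of positive measure.}

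\smallskip

The proof starts from the picture used in \cite{GT}. There one has a normally hyperbolic cylinder and homoclinic cylinders, and the dynamics is reduced to an iterated function system generated by the inner map and the scattering maps \cite{DLS}; see also \cite{Mo,NP,GLS,Pa}. This reduction needs the homoclinic intersections to be strongly transverse. All the orbits it produces keep one strongly expanding direction, so none of them is elliptic. Gelfreich and Turaev note that strong transversality is likely to fail somewhere near a resonance of an a priori stable system. We make use of this failure. At a fold of the homoclinic manifold the strongly expanded vector is turned into a central one. If the orbit then spends a suitable time near a saddle-centre, the expansion accumulated along the whole route is cancelled. The iterated function system serves to connect the saddle-centre, the fold and a given diffusing orbit to each other.

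The birth of elliptic orbits from homoclinic tangencies goes back to Newhouse \cite{N}. In dimension four it was studied by Gonchenko, Shilnikov and Turaev \cite{GST} for a saddle-focus. The diffusing orbit that we stabilise is taken from \cite{KZ,B}.

\section{Setting, hypotheses and results}

Let $\T=\R/\Z$. Let $H_0:\R^2\to\R$ be a $C^\infty$ function with $C_0^{-1}I\le\partial^2H_0\le C_0I$. Fix an integer $r\ge60$; we make no attempt to optimise this bound. We consider (\ref{H}) with $(\theta,p,t)\in\T^2\times\R^2\times\T$ in two cases.

\begin{itemize}
\item[I.] The extended phase space is $\mathcal M=\T^2\times\R^2\times\T$, and $\mathcal X$ is the Banach space of functions on $\mathcal M$ with bounded continuous derivatives up to order $r$. We put $\mathbb L=\{0\}$.
\item[II.] $H_0=|p|^2/2$, and $\mathcal M$ is the compact quotient of $\T^2\times\R^2\times\T$ by the maps
$$(\theta,p,t)\mapsto(\theta+t\ell,\,p+\ell,\,t),\qquad \ell\in\mathbb L=\Z^2 .$$
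We put $\mathcal X=C^r(\mathcal M)$.
\end{itemize}
In case II the flow descends to $\mathcal M$, and its time-one map is a symplectic map of $\T^4$ close to the shear $(\theta,p)\mapsto(\theta+p,p)$. For example, (\ref{Fr}) corresponds to $P=\chi(t)V(\theta-tp)$, $0\le t\le1$, where $\chi$ is a bump function on $(0,1)$ with integral one.

An open set $\mathcal V\subset\mathcal X$ is called a {\em cusp} if every $P$ from some open and dense subset of $\mathcal X$ has a neighbourhood $\mathcal N$ such that $\eps\mathcal N\subset\mathcal V$ for all sufficiently small $\eps>0$. Generic Arnold diffusion is proved in \cite{KZ} for an open and dense subset of a cusp.

We call a periodic orbit {\em KAM-stable} if its multipliers lie on the unit circle, have no resonances of order at most four, and the twist matrix of its Birkhoff normal form is non-degenerate. Such an orbit persists, and remains KAM-stable, under $C^r$-small perturbations. By the KAM theorem \cite{Po,Do}, each of its neighbourhoods contains a positive measure set of invariant tori.

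\begin{theorem}[main theorem]\label{main}
Let $U_1,\dots,U_m\subset\R^2$ be non-empty open sets. There is a cusp $\mathcal V\subset\mathcal X$ such that for every $\ell\in\mathbb L$ the following holds for all $\eps P$ from an open and dense subset of $\mathcal V$. The system (\ref{H}) has a KAM-stable periodic orbit in $\mathcal M$, of some period $n$, along a lift of which $p(t)$ visits $U_1,\dots,U_m$ in this order and
$$p(t+n)=p(t)+\ell .$$
\end{theorem}

All orbits on the KAM tori close to this periodic orbit also visit $U_1,\dots,U_m$, and they satisfy $p(t)=\ell t/n+O(1)$ for all $t\in\R$.

\begin{corollary}\label{ballistic}
In case II, for an open and dense subset of a cusp, the drift velocity $v=\lim_{t\to\infty}p(t)/t$ is non-zero on a set of positive Lebesgue measure, and
$$\lim_{t\to\infty}\frac1{t^2}\int_{\T^4}\bigl(\xi\cdot(p(t)-p(0))\bigr)^2\,d\theta\,dp>0\qquad\mbox{for all }\xi\in\R^2\setminus\{0\}.$$
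For a residual subset of the cusp, the distribution of $v$ has a non-zero atom on every rational ray.
\end{corollary}

Indeed, $v$ exists almost everywhere by the ergodic theorem, and the limit equals $\int(\xi\cdot v)^2$ by bounded convergence. It remains to apply the theorem to $\ell=(1,0)$ and $\ell=(0,1)$, and then to all $\ell$.

\begin{corollary}\label{dense}
In case I, let $\mathbb B\subset\R^2$ be a ball and $\rho>0$. For an open and dense subset of a cusp there is a positive measure set of KAM tori, each of which passes within distance $\rho$ of every point of $\T^2\times\mathbb B\times\T$.
\end{corollary}

To see this, take a $\rho/2$-net $\{p_j\}$ in $\mathbb B$ with non-resonant vectors $(\partial H_0(p_j),1)$, and let $U_j$ be a small neighbourhood of $p_j$. If the perturbation is small, every orbit which visits $U_j$ passes within $\rho/2$ of every point of $\T^2\times\{p_j\}\times\T$.

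\begin{remark}{\em
The theorem concerns the smooth category, two and a half degrees of freedom, and topological genericity. We obtain no lower bound on the measure or on the velocity, and we do not claim that the conclusion holds for almost every $\eps$. The quadratic growth in Corollary \ref{ballistic} is thus compatible with diffusive behaviour on very long finite time intervals. Corollary \ref{dense} does not prove the quasi-ergodic hypothesis.}
\end{remark}

We derive the main theorem from a result which does not involve closeness to integrability. Let $(\Sigma,\Omega)$ be a four-dimensional symplectic manifold and let $\Phi$ be a symplectic diffeomorphism between open subsets of $\Sigma$. A {\em $C^r$-small perturbation} of $\Phi$ is a map $\Phi\circ\psi$, where $\psi$ is generated by a $C^r$-small, compactly supported, time-dependent Hamiltonian.

Let $N\subset\Sigma$ be a locally invariant, normally hyperbolic, symplectic two-dimensional cylinder, and put $F=\Phi|_N$. We say that $N$ is {\em $k$-normally hyperbolic} if $\alpha^k\lambda_0<1$ in a suitable metric. Here $\alpha>1$ bounds $\|DF^{\pm1}\|$, and $\lambda_0$ bounds the contraction by $D\Phi$ in the stable direction and by $D\Phi^{-1}$ in the unstable one. If $\Phi$ is $C^k$, then $N$ and its local stable and unstable manifolds can be taken $C^k$. They are foliated by the one-dimensional strong leaves $W^{ss}(x)$ and $W^{uu}(x)$, $x\in N$, and the projections $\pi^s$ and $\pi^u$ along the leaves are $C^{k-1}$ \cite{HPS,Fe}.

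The manifolds $W^u$ and $W^s$ are hypersurfaces. Their tangent spaces are the $\Omega$-orthogonal complements of the vectors $e^u$ and $e^s$ tangent to the strong leaves \cite[Proposition 5.1]{GT}. So a homoclinic point is {\em transverse} when $e^u$ and $e^s$ are not parallel, and it is {\em strongly transverse}, in the sense of \cite{GT}, when $\Omega(e^u,e^s)\ne0$. We call it a {\em fold point} if it is transverse and $\Omega(e^u,e^s)=0$.

A {\em homoclinic cylinder} is a compact annulus $B$ of strongly transverse homoclinic points which is disjoint from its iterates and is embedded into $N$ by both $\pi^u$ and $\pi^s$. Its scattering map $S_B=\pi^s\circ(\pi^u|_B)^{-1}$ is exact symplectic \cite{DLS}, \cite[Section 5.1]{GT}. We assume the following.

\begin{itemize}
\item[{[C1]}] $N$ contains compact annuli $A_0\subset A_1\subset A_2$, each in the interior of the next, bounded by essential $C^1$ circles. The map $F$ preserves $A_0$, $A_2$ and each of their boundary circles, and it is minimal on the boundary circles of $A_0$.
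\item[{[C2]}] There are homoclinic cylinders $B$ and $B'$ with disjoint orbits and with projections in $A_2$. For some $j\ge0$ the map $S=F^j\circ S_B$ is defined near $A_1$ and preserves $A_1$ and each of its boundary circles.
\item[{[C3]}] There is a compact arc of transverse homoclinic points, with both projections in $\inte A_0$, along which $\Omega(e^u,e^s)$ changes sign.
\item[{[C4]}] $F$ has a fixed point $O\in\inte A_0$ with multipliers on the unit circle, and $S_{B'}^{\pm1}(O)\in\inte A_0$.
\end{itemize}

The union of $A_2$ with the orbits of $B$, $B'$ and the arc is a compact set, which we call a {\em folded channel}. It is {\em persistent} if every sufficiently $C^r$-small perturbation also satisfies [C1]--[C4], with the annuli, the cylinders and the arc close to the original ones.

\begin{theorem}\label{channel}
There is an absolute constant $k_0$ with the following property. Let $\Phi$ be $C^\infty$ and have a persistent folded channel whose cylinder is $(r+k_0)$-normally hyperbolic. Let $z_*$ be a strongly transverse homoclinic point with $\pi^uz_*,\pi^sz_*\in\inte A_0$. Let $\mathcal O$ be a neighbourhood of the channel, let $\Phi^iz_*\in\mathcal O$ for $|i|\ge i_*$, and let $\delta>0$. Then an arbitrarily $C^r$-small smooth perturbation of $\Phi$ has a KAM-stable periodic orbit which consists of one segment $\delta$-close to $(\Phi^iz_*)_{|i|\le i_*}$ and one segment contained in $\mathcal O$.
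\end{theorem}

The proof is organised as follows. In Section \ref{ifs} we perturb $\Phi$ so that the iterated function system $\{F,S\}$ becomes transitive on $A_0$. In Section \ref{loop} we use this to create a homoclinic loop of the saddle-centre $O$ which follows the orbit of $z_*$ and passes through a fold point. In Section \ref{elliptic} we find elliptic orbits near the loop, which proves Theorem \ref{channel}. In Section \ref{resonance} we show that a generic nearly integrable system has a folded channel near a weak double resonance, and that the channel contains an Aubry set. In Section \ref{final} the results of \cite{KZ,B} supply the point $z_*$.

We make a bounded number of successive perturbations. Each of them costs a bounded number of derivatives, and $k_0$ is chosen to cover the total loss. We keep the same notation for the perturbed map and for the continuations of the channel and of $z_*$.

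\section{Transitivity of the iterated function system}\label{ifs}

\subsection{Perturbations of the inner and scattering maps}

Let $Y\subset\Sigma$ be a symplectic surface and let $h$ be a compactly supported time-dependent Hamiltonian on $Y$, with time-one map $\phi_h$. Extend $h$ to a tubular neighbourhood whose fibres are $\Omega$-orthogonal to $Y$, keeping it constant on the fibres, and cut it off away from $Y$. The resulting map $\psi$ preserves $Y$ and equals $\phi_h$ on it.

For $Y=N$ the perturbation $\Phi\circ\psi$ replaces $F$ by $F\circ\phi_h$. For $Y=B$ we take the support so thin that it misses $A_2$, the other iterates of $B$ and the orbit of $B'$. Then $F$ and $S_{B'}$ do not change, while $S$ becomes $S\circ\phi_h$, where $B$ is identified with $\pi^uB$. The same applies to $B'$. Compare \cite[Lemma 6.3]{GT}.

We need two facts from surface dynamics.

\begin{itemize}
\item[(a)] For a residual set of area-preserving $C^k$ diffeomorphisms of the sphere, $k\ge1$, no multiplier of a periodic point is a root of unity \cite{R}, and there are no periodic points on the boundary of a periodic open disc whose complement has more than one point \cite{M81}, \cite[Theorem 8.3]{KLN}.
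\item[(b)] If an invariant continuum of an area-preserving homeomorphism of the sphere contains no periodic points, then it is annular. In particular, its complement has at most two components \cite{K}.
\end{itemize}

First we perturb $F$ near $O$ so that the multipliers of $O$ are not real. The point $O$ then persists. Next we embed a neighbourhood of $A_2$ into the sphere $\mathbb S^2$, preserving area. Since $F$ has an invariant essential circle, it is exact, so its restriction to a neighbourhood of $A_2$ extends to an area-preserving diffeomorphism of $\mathbb S^2$. We approximate the extension by a diffeomorphism satisfying (a). The two differ by the time-one map of a small Hamiltonian, which we cut off outside a neighbourhood of $A_2$ and realise as above.

Thus we may assume that $F|_{A_2}$ is the restriction of a diffeomorphism of $\mathbb S^2$ satisfying (a). In particular, $DF(O)$ is conjugate to an irrational rotation. The map $F$ is not changed again.

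\subsection{Obstructions and their destruction}

The argument of this subsection is a local version of the theorem of Koropecki and Nassiri on generic pairs of area-preserving maps \cite{KN}. The use of (a) and (b) is theirs. The count of parameters in Lemma \ref{chains} is modelled on \cite[Lemma 6.2]{GT}.

Call one of the two components of $\mathbb S^2\setminus A_2$ the upper cap. For a non-empty connected open $F$-periodic set $V\subset\inte A_2$, let $\Delta(V)$ be the component of $\mathbb S^2\setminus\bar V$ which contains the upper cap. It is a periodic open disc. Its boundary is connected and lies in $\bar V$, so $\Delta(V)$ is the interior of its closure. A {\em chain} is a family of sets totally ordered by inclusion.

\begin{lemma}\label{nested}
The sets $\Delta(V)$ form a countable union of chains.
\end{lemma}

\pf It is enough to show that $\Delta=\Delta(V)$ and $\Delta'=\Delta(V')$ are nested when $V$ and $V'$ contain the same disc from a countable base. This disc misses $\bar\Delta\cup\bar\Delta'$.

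Suppose that $\partial\Delta$ and $\partial\Delta'$ intersect. Their union is a continuum invariant under an iterate of $F$, and by (a) it has no periodic points. Its complement is the disjoint union of the open sets
$$\Delta\cap\Delta',\qquad \Delta\setminus\bar\Delta',\qquad \Delta'\setminus\bar\Delta,\qquad \mathbb S^2\setminus(\bar\Delta\cup\bar\Delta').$$
The first and the last are non-empty. By (b) the other two are empty, so $\Delta=\Delta'$.

Suppose now that the boundaries are disjoint. If $\partial\Delta'$ misses $\Delta$, then $\Delta\subset\Delta'$ by connectedness. Similarly, if $\partial\Delta$ misses $\Delta'$, then $\Delta'\subset\Delta$. In the remaining case $\partial\Delta'\subset\Delta$ and $\partial\Delta\subset\Delta'$. Then $\Delta\cup\Delta'$ is a proper open and closed subset of the sphere, which is impossible.
\epf

We write $|D|$ for the area of $D$. Let $\mathcal H$ be the Fr\'echet space of smooth functions on $[0,1]\times\mathbb S^2$ which vanish outside $[0,1]\times A_1$.

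\begin{lemma}\label{chains}
Let $\mathcal E$ and $\mathcal E'$ be countable unions of chains of measurable subsets of $A_1$. For a residual set of $h\in\mathcal H$ there are no $D\in\mathcal E$ and $D'\in\mathcal E'$ such that $\phi_h(D)=D'$ and $0<|D|<|A_1|$.
\end{lemma}

\pf We identify sets which differ by a null set and use the distance $|D_1\triangle D_2|$. On a chain this distance is the difference of the areas. So the closure of a chain is a compact chain.

If $0<|D'|<|A_1|$, the indicator of $D'$ has a non-zero distributional gradient in $\inte A_1$. Hence there are smooth functions $h_1,h_2$ supported in $\inte A_1$ with $\int_{D'}\{h_1,h_2\}\ne0$, and this inequality is open in $D'$. By the Baire theorem we may therefore assume that $\mathcal E$ and $\mathcal E'$ are compact chains and that the same pair $h_1,h_2$ works for all $D'\in\mathcal E'$. We must show that the closed set of those $h$ for which $\phi_h(D)=D'$ for some $D\in\mathcal E$, $D'\in\mathcal E'$ has empty interior.

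For $\xi\in\R^2$ let $\chi_\xi$ be the time-one map of $\xi_1h_1+\xi_2h_2$, and put $m(D)=(\int_Dh_1,\int_Dh_2)$. The derivative of $\xi\mapsto m(\chi_\xi D')$ at zero is the antisymmetric matrix with the entries $\pm\int_{D'}\{h_1,h_2\}$, and the second derivatives are uniformly bounded. So there is $c>0$ such that
$$|m(\chi_\xi D')-m(\chi_{\tilde\xi}D')|\ge c|\xi-\tilde\xi|$$
for all small $\xi,\tilde\xi$ and all $D'\in\mathcal E'$.

Fix $h$. Suppose that $\phi_hD=\chi_\xi D'$ and $\phi_h\tilde D=\chi_{\tilde\xi}\tilde D'$, and let $a$ and $\tilde a$ be the areas of these two sets. Then
$$c|\xi-\tilde\xi|\le|m(\phi_hD)-m(\phi_h\tilde D)|+|m(\chi_{\tilde\xi}\tilde D')-m(\chi_{\tilde\xi}D')|\le C|a-\tilde a| .$$
Thus the small $\xi$ for which such an equality holds form a Lipschitz image of a subset of $\R$, which has zero measure in $\R^2$. For all other small $\xi$ the map $\chi_\xi^{-1}\circ\phi_h$ sends no element of $\mathcal E$ to an element of $\mathcal E'$. This map is generated by an element of $\mathcal H$ which tends to $h$ as $\xi\to0$.
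\epf

We apply the lemma to $\mathcal E=\{\Delta(V)\cap A_1\}$ and $\mathcal E'=\{S^{-1}(\Delta(V)\cap A_1)\}$, and replace $S$ by $S\circ\phi_h$ with a small $h$. The annulus $A_1$ remains invariant, and now
\begin{equation}\label{generic}
S(\Delta(V)\cap A_1)\ne\Delta(V')\cap A_1\qquad\mbox{whenever}\quad 0<|\Delta(V)\cap A_1|<|A_1| .
\end{equation}

By a {\em word} we mean a composition of the maps $F|_{\inte A_2}$ and $S|_{\inte A_1}$, on its natural domain.

\begin{proposition}\label{transitive}
For any non-empty open sets $U,U'\subset\inte A_0$, some word takes a point of $U$ into $U'$.
\end{proposition}

\pf Let $X$ be the union of the images of $U$ under all words. It is open, $F(X)\subset X$, and $S(X\cap\inte A_1)\subset X\cap\inte A_1$. As both maps preserve area, both inclusions are dense. So the disjoint open sets $\inte\bar X$ and $\inte A_2\setminus\bar X$ are $F$-invariant, and their intersections with $\inte A_1$ are $S$-invariant.

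Assume that $X$ misses $U'$. Then both these sets meet $\inte A_0$. Let $C^+$ and $C^-$ be the upper and the lower boundary circles of $A_0$. By minimality, an open invariant set which meets one of the circles contains it. So one of our two sets, which we call $W$, misses $C^+$, and $W$ either contains $C^-$ or misses it.

Let $V_0$ be a component of $W\cap A_0$; if $C^-\subset W$, take the component which contains $C^-$. Then $S(V_0)$ is a component of $W\cap S(A_0)$. Let $V$ and $V'$ be the components of $W$ containing $V_0$ and $S(V_0)$. They are $F$-periodic, because $F$ preserves area.

If $C^-$ misses $W$, then so do $S(C^\pm)$, and $V=V_0$, $V'=S(V_0)$. If $C^-\subset W$, then $V$ differs from $V_0$ only below the circle $C^-\subset V_0$, and $V'$ differs from $S(V_0)$ only below the circle $S(C^-)\subset S(V_0)$. In both cases $\Delta(V)$ and $\Delta(V')$ are the upper components of the complements of $\bar V_0$ and $S(\bar V_0)$. The map $S|_{A_1}$ extends to a homeomorphism of the sphere which preserves each component of $\mathbb S^2\setminus A_1$. Therefore
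$$S(\Delta(V)\cap A_1)=\Delta(V')\cap A_1 .$$
The set $\Delta(V)\cap A_1$ contains the part of $A_1$ above $C^+$ and misses $V_0$. This contradicts (\ref{generic}).
\epf

Call a point $x\in\inte A_0$ {\em forward good} if $x$ and all its images under words are forward recurrent for $F$, and the closure of the set of these images contains $A_0$. Recurrent points are residual in $A_2$ by the Poincar\'e recurrence theorem, and there are countably many words, each a diffeomorphism between open sets. So Proposition \ref{transitive} implies that forward good points are residual in $A_0$. The same is true for {\em backward good} points, which are defined by means of $F^{-1}$ and $S^{-1}$.

Finally we perturb $S_{B'}$, which does not affect $F$ and $S$. We first achieve $S_{B'}^{-1}(O)\ne O$. Then, by independent changes near $O$ and near $S_{B'}^{-1}(O)$, we achieve that
\begin{equation}\label{good}
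S_{B'}(O)\ \mbox{is forward good},\qquad S_{B'}^{-1}(O)\ \mbox{is backward good}.
\end{equation}
Near $z_*$ the homoclinic set is a surface on which $\pi^s$ is a local diffeomorphism. Moving $z_*$ slightly along this surface, we may assume that $\pi^sz_*$ is forward good.

\section{A homoclinic loop through the fold}\label{loop}

By [C3] there is a fold point $z$ with both projections in $\inte A_0$. It is not strongly transverse, so it does not lie on the orbits of $B$, $B'$ or $z_*$. These orbits, and the orbit of $z$, accumulate only on $A_2$. Fix a small size for the local leaves. We can choose a closed ball $Q\subset\mathcal O$ around $z$ which misses the orbits of $B$, $B'$ and $z_*$, the other points of the orbit of $z$, and the sets $W^u_{loc}(A_2)$, $W^s_{loc}(A_2)\subset\mathcal O$.

The next lemma uses recurrence to dispose of the inner dynamics, as is done in \cite{GT,GLS}. We need it for curves rather than for points.

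\begin{lemma}\label{step}
Let $w$ be a strongly transverse homoclinic point, let $x=\pi^uw$ and $y=\pi^sw$ lie in $A_2$, and let $y$ be forward recurrent. Let arcs $\gamma_i$ converge to $W^{uu}_{loc}(x)$ in $C^1$. Then $W^{uu}_{loc}(y)$ is a $C^1$-limit of forward images of subarcs of the $\gamma_i$. The intermediate images shadow an arbitrarily long piece of the orbit of $w$ arbitrarily closely, and after that they stay in any prescribed neighbourhood of $W^u_{loc}(A_2)$.
\end{lemma}

\pf Take $l$ so large that $w'=\Phi^{-l}w$ is an interior point of $W^{uu}_{loc}(x)$. By strong transversality this leaf crosses $W^s$ transversely at $w'$. So its tangent enters the strong unstable cone under iteration, while the orbit of $w'$ is asymptotic to that of $F^{-l}y$. The inclination lemma for strong unstable leaves (\cite{Sa}; it follows from the contraction of the graph transform \cite{HPS}) gives subarcs $\gamma^n\subset W^{uu}_{loc}(x)$ shrinking to $w'$ such that the $C^1$-distance between $\Phi^{l+n}\gamma^n$ and $W^{uu}_{loc}(F^ny)$ tends to zero. Their intermediate images behave as stated. Choose a large $n$ with $F^ny$ close to $y$. Then choose $i$ so large that a subarc of $\gamma_i$ stays $C^1$-close to $\gamma^n$ during $l+n$ iterations.
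\epf

\begin{proposition}\label{looplemma}
An arbitrarily small perturbation supported in $Q$ creates an orbit in $W^{uu}(O)\cap W^{ss}(O)$ along which the tangents to these two curves are $\Omega$-orthogonal and not parallel. This orbit follows $(\Phi^iz_*)_{|i|\le i_*}$ once, as closely as we wish, and otherwise stays in $\mathcal O$.
\end{proposition}

\pf Let $X_0$ be the set of $x\in A_2$ such that $W^{uu}_{loc}(x)$ is a $C^1$-limit of arcs of $W^{uu}(O)$ whose backward orbits lie in $\mathcal O\setminus Q$. Define $X_1$ in the same way, but require the backward orbits to avoid $Q$, to follow $(\Phi^iz_*)_{|i|\le i_*}$ once with a prescribed accuracy, and otherwise to lie in $\mathcal O$.

Both sets are closed and forward $F$-invariant. By Lemma \ref{step} applied to the points of $B$, if one of them contains a forward good point, then it contains all its images under words, and hence contains $A_0$.

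Clearly $O\in X_0$. By (\ref{good}) and Lemma \ref{step} applied to a point of $B'$, we get $S_{B'}(O)\in X_0$. So $X_0\supset A_0$, and in particular $\pi^uz_*\in X_0$. Lemma \ref{step} applied to $z_*$ gives $\pi^sz_*\in X_1$. So $X_1\supset A_0$, and in particular $\pi^uz\in X_1$.

A backward iterate of $z$ lies in the local leaf of a point of $A_0\subset X_1$. Iterating the approximating arcs forward, we obtain points $w^-\in W^{uu}(O)$ arbitrarily close to $z$, where the tangent to $W^{uu}(O)$ is arbitrarily close to $e^u(z)$. The past of $w^-$ avoids $Q$ and has the required form. The same argument for $\Phi^{-1}$, without the passage near $z_*$, gives points $w^+\in W^{ss}(O)$ close to $z$, with tangent close to $e^s(z)$, whose future lies in $\mathcal O\setminus Q$.

The vectors $e^u(z)$ and $e^s(z)$ are $\Omega$-orthogonal and not parallel. So, in a Darboux chart around $z$, there is an affine symplectic map close to the identity which takes $w^-$ to $w^+$ and takes the tangent at $w^-$ to a line $\Omega$-orthogonal to, and different from, the tangent at $w^+$. It is generated by a small polynomial Hamiltonian of degree two. Multiplying this Hamiltonian by a fixed cut-off function supported in $Q$, we obtain $\psi$. The past of $w^-$ and the future of $w^+$ are not affected when $\Phi$ is replaced by $\Phi\circ\psi$.
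\epf

\section{Elliptic orbits near the loop}\label{elliptic}

\begin{proposition}\label{birth}
Let $\Phi$ have the loop described in Proposition \ref{looplemma}. For any $\beta_1,\beta_2\in\R$, an arbitrarily small perturbation of $\Phi$ has a periodic orbit with the multipliers $e^{\pm i\beta_1},e^{\pm i\beta_2}$ which makes one round along the loop, arbitrarily close to it.
\end{proposition}

\pf Take a Darboux chart at $O$ with a symplectic basis $e_u,e_s,e_1,e_2$ in which
$$D:=D\Phi(O)=\operatorname{diag}(\lambda,\lambda^{-1},R_\beta),\qquad|\lambda|>1,$$
where $R_\beta$ is an irrational rotation. Choose points $a^+\in W^{ss}_{loc}(O)$ and $a^-\in W^{uu}_{loc}(O)$ of the loop close to $O$, with $\Phi^la^-=a^+$.

By \cite[Lemma 3.1]{GT}, applied with the initial central coordinate equal to $O$, for each large $n$ there is an orbit segment $x_0,\dots,x_n$ such that
\begin{equation}\label{passage}
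|x_j-O|\le C\varkappa^{\min(j,n-j)},\qquad x_0\to a^+,\quad x_n\to a^-\quad(n\to\infty),
\end{equation}
where $C$ and $\varkappa<1$ do not depend on $n$. Put $L_n=D\Phi^n(x_0)$. We first find the asymptotics of $L_n$ and of its second exterior power $\wedge^2L_n$.

Along the forward orbit of $a^+$ the differences $D\Phi-D$ are summable. By the discrete Levinson theorem \cite{BL} there is a basis $f^+_u,f^+_s,f^+_1,f^+_2$ at $a^+$ whose images under $D\Phi^j$ are
\begin{equation}\label{frames}
\lambda^j(e_u+o(1)),\qquad\lambda^{-j}(e_s+o(1)),\qquad R_\beta^je_1+o(1),\qquad R_\beta^je_2+o(1)
\end{equation}
as $j\to+\infty$. Invariance of $\Omega$ shows that all pairings of these vectors are standard, except possibly $\Omega(f_u^+,f_i^+)$, $i=1,2$. Adding a combination of $f_1^+,f_2^+$ to $f_u^+$ makes the basis symplectic and preserves (\ref{frames}). In the same way we get a symplectic basis $f^-_u,f^-_s,f^-_1,f^-_2$ at $a^-$ which satisfies (\ref{frames}) as $j\to-\infty$. The vectors $f_s^+$ and $f_u^-$ are tangent to $W^{ss}(O)$ and $W^{uu}(O)$.

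Let $R$ be any rotation, and let $n\to\infty$ along a sequence with $R_\beta^n\to R$. We claim that
\begin{equation}\label{limits}
\lambda^{-n}L_n\to\Pi,\qquad\lambda^{-n}\wedge^2L_n\to\Pi_R,
\end{equation}
where $\Pi f_u^+=f_u^-$, $\Pi_R(f_u^+\wedge f_i^+)=f_u^-\wedge Rf_i^-$ for $i=1,2$, and both maps vanish on the other basis elements. Indeed, $D/\lambda$ and $\wedge^2D/\lambda$ have norm one. By (\ref{passage}), all partial products of the normalised matrices along the segment are uniformly bounded, and the product over $J\le j<n-J$ differs by $O(\varkappa^J)$ from the corresponding power of $D/\lambda$ or $\wedge^2D/\lambda$. For fixed $J$, the first and the last $J$ factors converge to those along the orbits of $a^+$ and $a^-$. Letting $n\to\infty$, and then $J\to\infty$, we get (\ref{limits}) from (\ref{frames}).

Let $G$ be the symplectic matrix of $D\Phi^l(a^-)$ in the bases $f^-$ and $f^+$. We write it in blocks with the indices $u,s,c$, where $c$ stands for the two central coordinates. The vector $Gf_u^-$ is $\Omega$-orthogonal to $f_s^+$ and not parallel to it. This means that
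$$G_{uu}=0,\qquad G_{cu}\ne0 .$$
Similarly, $G^{-1}f_s^+$ is $\Omega$-orthogonal to $f_u^-$ and not parallel to it, so it has a non-zero central component. Since $\Omega(Gf_i^-,f_s^+)=\Omega(f_i^-,G^{-1}f_s^+)$, we also have $G_{uc}\ne0$. We now choose the rotation $R$ so that
$$G_{uc}RG_{cu}=0 .$$

For a symplectic matrix $G'$ put
$$\Theta(G')=\bigl(\tr(G'\Pi),\ \tr(\wedge^2G'\,\Pi_R)\bigr)=\bigl(G'_{uu},\ G'_{uu}\tr(G'_{cc}R)-G'_{uc}RG'_{cu}\bigr).$$
Then $\Theta(G)=0$. The symplectic group is transitive on non-zero vectors, so it has a one-parameter subgroup $\Xi_{\xi_1}$ for which $(\Xi_{\xi_1}G)_{uu}$ has a non-zero derivative at zero. Let
$$G(\xi)=\Xi_{\xi_1}\,G\,\operatorname{diag}(1,1,R_{\xi_2}).$$
The first component of $\Theta(G(\xi))$ does not depend on $\xi_2$. The $\xi_2$-derivative of the second component at zero is $-G_{uc}RR_{\pi/2}G_{cu}\ne0$. So $\xi\mapsto\Theta(G(\xi))$ is a local diffeomorphism at zero.

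Fix a point of the loop between $a^-$ and $a^+$, and a small ball around it which misses the rest of the loop. The forward orbit of $x_n$ and the backward orbit of $x_0$ both come to this ball, at points which converge to its centre. As in Proposition \ref{looplemma}, we join them by a perturbation supported in the ball which is affine near the centre. Its linear part is at our disposal, and we take the one which changes $G$ into $G(\xi)$. We obtain a periodic orbit with the monodromy matrix $M=G_n(\xi)L_n$, where $G_n(\xi)\to G(\xi)$ uniformly in small $\xi$. By (\ref{limits}),
$$\lambda^{-n}\bigl(\tr M,\ \tr\wedge^2M\bigr)\to\Theta(G(\xi))$$
uniformly as well. By invariance of the degree, for any given real $a,b$ and all large $n$ in our sequence there are $\xi^{(n)}\to0$ for which $\tr M=a$ and $\tr\wedge^2M=b$. The characteristic polynomial of $M$ is then $\zeta^4-a\zeta^3+b\zeta^2-a\zeta+1$, and we choose $a,b$ so that it has the prescribed roots. The perturbation tends to zero as $n\to\infty$.
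\epf

\noindent{\em Proof of Theorem \ref{channel}.} Apply Propositions \ref{looplemma} and \ref{birth} with $\beta_1,\beta_2$ free of resonances of order at most four. The periodic orbit, its position and this property of its multipliers persist, so we may replace the total perturbation by a smooth one. A last small change of the $3$-jet of the map at one point of the orbit makes the twist matrix non-degenerate.
\epf

\section{A folded channel near a weak double resonance}\label{resonance}

We return to the system (\ref{H}). A {\em resonant segment} is a compact arc $\Gamma$ of a curve $\{p:\kk_1\cdot(\partial H_0(p),1)=0\}$, where $\kk_1\in\Z^3$ and the first two components of $\kk_1$ are coprime.

For $c\in\R^2$ let $\mathcal A(c)$ be the Aubry set in the extended phase space, see \cite{B,KZ}. Let $L$ be the Lagrangian, and let $-\alpha(c)$ be the minimal average of $L-c\cdot\dot\theta$. The set $\mathcal A(c)$ is compact and invariant, and every orbit segment in it minimises $\int(L-c\cdot\dot\theta+\alpha(c))\,dt$ among the curves of arbitrary duration with the same end points in $\T^2\times\T$.

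\begin{proposition}\label{station}
Let $\Gamma$ be a resonant segment, $\mathcal F\subset\Gamma$ a finite set, $\mathcal N\subset\mathcal X$ a non-empty open set, and $k$ an integer. There are a point $p_0\in\Gamma\setminus\mathcal F$, points $c_\eps=p_0+O(\sqrt\eps)$ of $\Gamma$, a non-empty open set $\mathcal N'\subset\mathcal N$ and $\eps_0>0$ such that the following holds for $P\in\mathcal N'$ and $0<\eps<\eps_0$.
\begin{enumerate}
\item The flow has a smooth cross-section $\Sigma$ whose return map has a folded channel with a $k$-normally hyperbolic cylinder. The channel persists under $C^r$-small changes of the Hamiltonian, and $p=p_0+O(\sqrt\eps)$ on all its orbits.
\item The set $\mathcal A(c_\eps)$ consists of orbits through a compact subset of $\inte A_0$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

\subsection{The normal form}

Take an interior point of $\Gamma$. We can find $P_0\in\mathcal N$ which, for $p$ near this point, is a trigonometric polynomial in $(\theta,t)$ with smooth coefficients. We can also assume that the sum of its harmonics proportional to $\kk_1$, as a function of $q=\kk_1\cdot(\theta,t)\in\T$, has a unique global maximum, and that the maximum is non-degenerate. In case II all modifications are made over a small ball of actions and are extended by periodicity.

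Each vector not proportional to $\kk_1$ is resonant at no more than one point of $\Gamma$. So there is a nearby point $p_0\in\Gamma\setminus\mathcal F$ with a rational frequency $\omega_0=\partial H_0(p_0)$ at which no other harmonic of $P_0$ is resonant. Complete $\kk_1$ to a basis $\kk_1,\kk_2$ of the lattice $\{\kk\in\Z^3:\kk\cdot(\omega_0,1)=0\}$, and then to a basis $\kk_1,\kk_2,\kk_3$ of $\Z^3$. Let $\bar\kk_i\in\Z^2$ denote the first two components of $\kk_i$. Introduce the variables
$$(q,\varphi,\vartheta)=\bigl(\kk_i\cdot(\theta,t)\bigr)_{i=1,2,3},\qquad p=p_0+\sqrt\eps\,(y_1\bar\kk_1+y_2\bar\kk_2),\qquad\tau=\sqrt\eps\,t .$$
Then $t=n_1q+n_2\varphi+n_3\vartheta$ with integers $n_i$, and $n_3\ne0$. Let $\bar P(q,\varphi)$ be the average of $P(\cdot,p_0,\cdot)$ over $\vartheta$. By construction $\bar P_0$ is a function $Z(q)$. Shifting $q$ and ignoring a constant, we assume that $\max Z=Z(0)=0$.

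For bounded $y$ the Hamiltonian in the slow time $\tau$ is $K(y)+P(\cdot,p_0,\cdot)+O(\sqrt\eps)$, where $K$ is a positive definite quadratic form. There is only one fast angle, $\vartheta$. Each standard averaging step gains a factor $\sqrt\eps$ and costs at most two derivatives. So, after a symplectic change which is $O(\sqrt\eps)$-close to the identity, the Hamiltonian becomes
\begin{equation}\label{nf}
\bar H(q,\varphi,y)+\eps^{10}\mathcal R(q,\varphi,y,\vartheta),\qquad\bar H=K(y)+\bar P(q,\varphi)+O(\sqrt\eps).
\end{equation}
The estimates, and a bound for $\mathcal R$, hold in $C^{12}$, uniformly for $P$ in a bounded subset of $\mathcal X$.

Write $K=\frac a2(y_1+\kappa y_2)^2+\frac b2y_2^2$ with $a,b>0$, and put $\eta=y_1+\kappa y_2$, $\nu=by_2$. The system $K+Z$ reads
$$q'=a\eta,\qquad\eta'=-Z'(q),\qquad\varphi'=\nu+\kappa q',\qquad\nu'=0 .$$
It has the normally hyperbolic cylinder $\{q=\eta=0\}$ and the homoclinic orbits
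$$q=q_0(\tau),\qquad\varphi=\varphi_0+\nu\tau+\kappa q_0(\tau),$$
where $q_0$ increases from $0$ to $1$. Fix $\nu_0>|\kappa|\max q_0'$. For $\nu$ near $\nu_0$ we have $\varphi'>0$ near the cylinder and near these orbits.

\subsection{Splitting with a fold}

We now choose the weak part of the averaged potential. Let $\rho_1,\rho_2$ be smooth, even, compactly supported functions on $\R$. For $0<q<1$ put
$$Y(q,\varphi)=\rho_1(q_0^{-1}(q))\cos2\pi(\varphi-\kappa q)+\rho_2(q_0^{-1}(q))\sin4\pi(\varphi-\kappa q).$$
This is a smooth function on $\T^2$ which vanishes near $q=0$. With $x=2\pi\varphi_0$, its integral along the homoclinic orbit is the Melnikov potential
$$M(x,\nu)=\hat\rho_1(\nu)\bigl(\cos x+g(\nu)\sin2x\bigr),\qquad g(\nu)=\frac{\hat\rho_2(2\nu)}{\hat\rho_1(\nu)},$$
where $\hat\rho(\nu)=\int\rho(\tau)\cos(2\pi\nu\tau)\,d\tau$. The value and the derivative of $\hat\rho$ at a non-zero point are independent linear functionals of an even $\rho$. So we can arrange that
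$$\hat\rho_1(\nu_0)>0,\qquad g(\nu_0)=\tfrac12,\qquad g'(\nu_0)\ne0 .$$
Up to the positive factor $\hat\rho_1$ we have
$$\partial_xM=-\sin x+2g\cos2x,\qquad\partial^2_xM=-\cos x\,(1+8g\sin x).$$
At $\nu=\nu_0$ the function $\partial_xM$ has simple zeros at $x=\pi/6$ and $x=5\pi/6$. It also vanishes at $x=-\pi/2$, where $\partial_\nu\partial_xM\ne0$. Near this last point its zero set is a regular curve parametrised by $x$, and $\partial_x^2M$ changes sign along this curve.

Fix $\delta>0$ so small that the two simple zeros continue over $|\nu-\nu_0|\le5\delta$. We also require that, for all small perturbations of the system $K+Z$, every orbit which stays in the region
\begin{equation}\label{region}
|q|+|\eta|+|\nu-\nu_0|<\delta
\end{equation}
lies on the perturbed normally hyperbolic manifold. Next take a small $\mu>0$. Let $\mathcal N'\subset\mathcal N$ be a neighbourhood of $P_0+\mu Y$ of size much smaller than $\mu$, where $Y$ is cut off outside a neighbourhood of $p_0$. The number $\eps_0$ is chosen last.

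\medskip

Consider first (\ref{nf}) without the term $\mathcal R$. The energy $E=\bar H$ is conserved, and on the invariant cylinder it is close to $\nu^2/2b$. On the section $q=q_0(0)$ we use the coordinates $(\varphi,y_2,E,\tau)$, in which the symplectic form is $dy_2\wedge d\varphi-dE\wedge d\tau$. The stable and unstable manifolds meet this section in hypersurfaces $y_2=y^{s,u}(\varphi,E)$. The Melnikov formula gives
$$y^u-y^s=-2\pi\mu\,\partial_xM+o(\mu)\qquad\mbox{in }C^2 .$$
The strong leaves are the characteristic lines of the two hypersurfaces. Hence $\Omega(e^u,e^s)$ is a non-zero multiple of
$$\{y_2-y^u,\,y_2-y^s\}=\pm\partial_\varphi(y^u-y^s).$$
The hypersurfaces are transverse wherever the differential of $y^u-y^s$ does not vanish. So the two simple zeros give two cylinders of strongly transverse homoclinic orbits, parametrised by $(E,\vartheta)$. The curve through $x=-\pi/2$ gives an arc as in [C3], which we take so short that $|\nu-\nu_0|<\delta$ on it.

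Let $\Sigma$ be the section $\{\varphi=0\}$ in a neighbourhood of the unperturbed cylinder and its homoclinic orbits. We define it in the original variables, so that it is smooth, and identify it along flow lines with the section $\{\varphi=0\}$ in the variables of (\ref{nf}). Carrying the objects just found to $\Sigma$, we obtain $N$, $B$, $B'$ and the arc.

Put $\sigma=\sqrt\eps\,n_3\vartheta$, so that $\sigma'=1-\sqrt\eps(n_1q'+n_2\varphi')$. Without $\mathcal R$ the system preserves $E$ and commutes with translations in $\sigma$. So each of the maps $F$, $S_B$, $S_{B'}$ has the form
\begin{equation}\label{twist}
(E,\sigma)\mapsto(E,\sigma+T(E)).
\end{equation}
For $F$ the function $T$ is close to $1/\nu$, so $T'\ne0$. Therefore $T'\ne0$ also for $S=F^j\circ S_B$, if $j$ is a fixed large number. The derivatives of the iterates of (\ref{twist}) grow only linearly, so $N$ is $k$-normally hyperbolic.

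\subsection{The effect of the remainder}

As a function of $(q,\varphi,y,\sigma)$, the term $\eps^{10}\mathcal R$ is $O(\eps^4)$ in $C^{12}$. Pass to a finite cover on which $\sigma$ runs over a circle of length between $1$ and $2$. There this term is a regular perturbation, with all constants independent of $\eps$.

By \cite{HPS,Fe}, the cylinder $N$, its invariant manifolds and their foliations persist and depend smoothly on a parameter multiplying the remainder. The construction commutes with the deck translations, so these objects descend from the cover. The cylinder remains $k$-normally hyperbolic. The homoclinic cylinders and the arc persist by transversality. The maps $F$, $S$ and $S_{B'}$ differ from maps of the form (\ref{twist}) by $O(\eps^4)$ in $C^5$.

Near any level $E_*$ use the variables $\hat E=(E-E_*)/\sqrt\eps$ and $\vartheta\in\T$. For bounded $\hat E$, each of the maps $F$ and $S$ is $O(\sqrt\eps)$-close in $C^5$ to a linear twist map
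\begin{equation}\label{shear}
(\hat E,\vartheta)\mapsto\bigl(\hat E,\ \vartheta+\mathrm{const}+T'(E_*)\hat E/n_3\bigr).
\end{equation}
Both maps are exact symplectic; for $F$ this follows from the invariance of the Poincar\'e--Cartan integral. By the twist theorem \cite{Mos,Ru}, each of them has, within $O(\sqrt\eps)$ of any prescribed level, an invariant $C^1$ circle on which it is conjugate to a Diophantine rotation. The circle with a given rotation number depends continuously on the map.

We bound $A_0$ and $A_2$ by invariant circles of $F$ near $\nu=\nu_0\pm2\delta$ and $\nu=\nu_0\pm4\delta$. We bound $A_1$ by invariant circles of $S$ near $\nu=\nu_0\pm3\delta$, and we restrict $B$ and $B'$ to $|\nu-\nu_0|\le7\delta/2$. This gives [C1]--[C3].

To get [C4], choose $E_*$ with $\nu$ close to $\nu_0$ so that the constant in (\ref{shear}) for $F$ is an integer. Take two nearby invariant circles whose irrational rotation numbers lie on opposite sides of this integer. By the Poincar\'e--Birkhoff theorem $F$ has fixed points between them, and $\tr DF$ is close to $2$ at each of these points. If one of the traces equals $2$, we are done. Otherwise all these fixed points are non-degenerate and the sum of their indices is zero. One of them then has index $+1$, that is, $\tr DF<2$.

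A sufficiently small change of the Hamiltonian can be included in $\mathcal R$. So the channel is persistent, and the first statement of Proposition \ref{station} is proved.

\subsection{Position of the Aubry set}

Let $c=c_\eps$ be the point of $\Gamma$ with $\nu=\nu_0$. At this point $\eta=O(\sqrt\eps)$. We show that $\mathcal A(c)$ lies in an arbitrarily small region of the form (\ref{region}) if $\mu$ and $\eps$ are small. Similar estimates are used in \cite{BKZ}. The constants $C$ below do not depend on $\mu$ and $\eps$.

Let $w(\theta,t)$ solve $\omega_0\cdot\partial_\theta w+\partial_tw=\bar P-P(\cdot,p_0,\cdot)$, and put
$$\hat H(\theta,\xi,t)=H(\theta,c+\eps\partial_\theta w+\xi,t)+\eps\partial_tw-H_0(c).$$
At $\xi=0$ we have $\hat H=\eps\bar P+O(\eps^{3/2})$ and $\partial_\xi\hat H=\partial H_0(c)+O(\eps)$. The Lagrangian $\hat L$ of $\hat H$ differs from $L-c\cdot\dot\theta$ by a constant and a total derivative. Put $u=(\dot\theta-\partial H_0(c))/\sqrt\eps$ and $d=\operatorname{dist}(q,\Z)$. Since $-Z$ is comparable to $d^2$, uniform convexity gives, for small $\eps$,
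\begin{equation}\label{lagr}
C^{-1}(|u|^2+d^2)-C\mu\le\hat L/\eps\le C(|u|^2+d^2)+C\mu .
\end{equation}
As $c\in\Gamma$, the angle $q$ is constant along the curves with $u=0$. So the minimal average of $\hat L$ is $O(\eps\mu)$. We subtract it from $\hat L$, which preserves (\ref{lagr}). The orbits in $\mathcal A(c)$ now minimise $\int(\hat L/\eps)\,d\tau$ among curves of arbitrary duration.

Let $\tau_*=\mu^{-1/2}$. Any two points of $\T^2\times\T$, at which $d$ equals $d_1$ and $d_2$, can be joined as follows. Move to $\{q=0\}$ in slow time $1$. Travel inside $\{q=0\}$ for slow time about $\tau_*$ with $|u|\le C/\tau_*$; this is enough to reach any point of $\{q=0\}$. Then move to the end point in slow time $1$. The cost is at most $C(d_1^2+d_2^2+\sqrt\mu)$. Hence every orbit in $\mathcal A(c)$ satisfies
\begin{equation}\label{cost}
\int_{\tau_1}^{\tau_2}(|u|^2+d^2)\,d\tau\le C\bigl(d(\tau_1)^2+d(\tau_2)^2+\sqrt\mu+\mu(\tau_2-\tau_1)\bigr).
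\end{equation}
In particular, the integral over any interval of length $\tau_*$ is at most $C$, so each such interval contains a moment when $d^2\le C\sqrt\mu$. Given $\tau_0$, take such moments in $[\tau_0-1-\tau_*,\tau_0-1]$ and $[\tau_0+1,\tau_0+1+\tau_*]$ as $\tau_1$ and $\tau_2$. Then (\ref{cost}) gives
$$\int_{\tau_0-1}^{\tau_0+1}(|u|^2+d^2)\,d\tau\le C\sqrt\mu .$$
The function $(p-c)/\sqrt\eps$ is uniformly Lipschitz in $\tau$, and its modulus is at most $C(|u|+\sqrt\eps)$. Also $|q'|\le C|u|$. So $|p-c|/\sqrt\eps$ and $d$ are uniformly small on $\mathcal A(c)$. By the choice of $\delta$, the set $\mathcal A(c)$ lies on the normally hyperbolic manifold, strictly between the boundary circles of $A_0$. This completes the proof of Proposition \ref{station}.
\epf

\section{Proof of the main theorem}\label{final}

We use the forcing equivalence of cohomology classes introduced by Bernard. It is an equivalence relation on $\R^2$, defined in terms of the time-one map. We need the following two results. A {\em resonant path} is a connected finite union of resonant segments.

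\begin{theorem}[{\cite[Proposition 0.10]{B}}]\label{bernard}
Let $c_-,c_1,\dots,c_m,c_+$ be forcing equivalent. Given neighbourhoods of $\mathcal A(c_1),\dots,\mathcal A(c_m)$, there is an orbit which visits them in turn, is backward asymptotic to $\mathcal A(c_-)$, and is forward asymptotic to $\mathcal A(c_+)$.
\end{theorem}

\begin{theorem}[\cite{KZ}]\label{kz}
Let $\mathcal P$ be a resonant path in an open ball $\mathbb B$, and let $r\ge5$. Every $P$ from an open and dense subset of $C^r(\T^2\times\bar{\mathbb B}\times\T)$ has a neighbourhood $\mathcal N$ for which there are a finite set $\mathcal F\subset\mathcal P$ and numbers $C_1,\eps_1>0$ with the following property. For a residual set of perturbations in $\bigcup_{0<\eps<\eps_1}\eps\mathcal N$, all classes $c\in\mathcal P$ with $\operatorname{dist}(c,\mathcal F)>C_1\sqrt\eps$ are forcing equivalent.
\end{theorem}

In the arXiv version of \cite{KZ} this is Theorem 2.1, with the classes described in Section 1.4; the set $\mathcal F$ consists of the strong double resonances. The hypotheses involve only the restriction of the perturbation to the ball, since the minimising orbits of a class $c$, and in particular $\mathcal A(c)$, satisfy $p=c+O(\sqrt\eps)$. The centre and the radius of the ball are normalised there by an affine change of $p$.

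Theorem \ref{kz} also holds with $\mathcal X$ as the space of perturbations. Indeed, write $\mathcal P$ as a union of finitely many resonant paths, each contained in a ball of radius less than $1/2$ and each sharing a segment with one of the preceding ones. In both cases I and II, restriction to such a ball is a continuous linear surjection, hence an open map. So the preimages of open dense and of residual sets are again open dense and residual. It remains to intersect these sets and to use transitivity of the equivalence.

\medskip

\noindent{\em Proof of Theorem \ref{main}.} Resonant segments are dense in $\R^2$. Choose a resonant path $\mathcal P$ which meets all the $U_j$ and contains a segment $\Gamma$. In case II let it also contain $\Gamma+(1,0)$ and $\Gamma+(0,1)$.

Let $P$, $\mathcal N$ and $\mathcal F$ be as in Theorem \ref{kz}, with $\mathcal N$ arbitrarily small. Apply Proposition \ref{station} with $k=r+k_0$. We choose the excluded finite set so that $p_0\notin\mathcal F$ and, in case II, also $p_0+(1,0)$, $p_0+(0,1)\notin\mathcal F$. We obtain $\mathcal N'\subset\mathcal N$. Pick $c_j\in U_j\cap\mathcal P$ outside $\mathcal F$ and outside $p_0+\mathbb L$.

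Decrease $\eps_0$ so that $\eps_0<\eps_1$ and, for $\eps<\eps_0$, the following holds. The actions on $\mathcal A(c_j)$ lie in $U_j$. The classes $c_j$ and $c_\eps$, and in case II the two translates of $c_\eps$, are further than $C_1\sqrt\eps$ from $\mathcal F$. Let $\mathcal V$ be the union of the sets $\eps\mathcal N'$, $0<\eps<\eps_0$, over all choices of $P$ and $\mathcal N$. It is a cusp, and it does not depend on $\ell$.

Fix $\ell\in\mathbb L$. The conclusion of the theorem is an open property, so we only have to prove that it is dense in each set $\eps\mathcal N'$.

Start with a perturbation in $\eps\mathcal N'$ from the residual set of Theorem \ref{kz}. In case II the time-one map commutes with the integer translations of $p$, so the forcing relation is invariant under them. In both cases it follows that $c_\eps,c_1,\dots,c_m,c_\eps+\ell$ are equivalent. Theorem \ref{bernard} gives an orbit from $\mathcal A(c_\eps)$ to $\mathcal A(c_\eps+\ell)$ which visits $U_1,\dots,U_m$.

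These two Aubry sets have the same image in $\mathcal M$. So, by Proposition \ref{station}, in $\mathcal M$ we have an orbit homoclinic to the cylinder of the channel. Both its projections lie in $\inte A_0$, because $\inte A_0$ is invariant. This orbit is not recurrent. Hence, by adding a small function which is supported near one of its points and vanishes together with its differential along the orbit, we can make it strongly transverse. It then persists, and we can approximate the Hamiltonian by one which is $C^\infty$ over a large ball of actions.

Shrink $\Sigma$ slightly, if necessary, so that the homoclinic orbit misses its boundary. The first return map $\Phi$ is then defined and smooth near the channel and near all the points $\Phi^iz_*$ where this orbit meets $\Sigma$.

Every $C^r$-small perturbation $\Phi\circ\psi$ comes from a $C^r$-small perturbation of the Hamiltonian. To see this, pass to the autonomous Hamiltonian $H+e$, where $e$ is conjugate to $t$. In symplectic flow-box coordinates just after $\Sigma$, add to it the Hamiltonian which generates $\psi$, and solve the equation of the zero level for $e$.

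So Theorem \ref{channel} applies. Take $\mathcal O$ so small that $p$ stays close to $p_0$ between the successive returns which start in $\mathcal O$. Take $i_*$ so large that the segment $(\Phi^iz_*)_{|i|\le i_*}$ includes the visits to $U_1,\dots,U_m$, and take $\delta$ small. We obtain a KAM-stable periodic orbit which follows this segment once and keeps its action near $p_0$ for the rest of the period. Its lift visits $U_1,\dots,U_m$ in order, and its action increases by $\ell$ in one period.
\epf

\end{document}
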